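\documentclass{article}
\usepackage{amsmath,amssymb}

\title{Poincar\'e series on quasi-projective varieties:\\ completeness and relations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{tm}{Theorem}[section]
\newtheorem{lm}[tm]{Lemma}
\newtheorem{pr}[tm]{Proposition}
\newtheorem{rmk}[tm]{Remark}
\newtheorem{cor}[tm]{Corollary}
\newtheorem{defi}[tm]{Definition}
\newtheorem{fact}[tm]{Fact}

\newcommand\G{\Gamma}
\newcommand\g{\gamma}
\newcommand\e{\epsilon}
\newcommand\s{\sigma}
\newcommand\db{\bar\partial}
\newcommand\Om{\Omega}
\newcommand\HH{{\cal H}}
\newcommand\CC{{\cal C}}
\newcommand\fin{\hspace*{\fill}$\Box$}

\begin{document}
\maketitle

\begin{abstract}
We determine the image and the kernel of the Poincar\'e series map, in every weight $m\geq 2$, for an arbitrary Galois covering of a smooth quasi-projective variety. As an application, McMullen's theorem on Kra's theta conjecture is extended to all dimensions.
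\end{abstract}

\section{Introduction}

By a theorem that goes back to Poincar\'e, and that Ahlfors \cite{ah} and Bers \cite{be} put in its final form, every cuspidal $m$-differential, $m\geq 2$, on a hyperbolic Riemann surface of finite type is the sum of the translates of an integrable holomorphic form on the disc. Poincar\'e also asked which of these sums vanish. Ljan \cite{lj} showed that all relations are limits of the obvious ones; see \cite{he} and \cite{kr} for more explicit answers.

Both questions make sense in any dimension. Let $U$ be a smooth complex quasi-projective variety and $\pi:Y\to U$ be a Galois covering with group $\G$, finite or not. For a complex manifold $V$, put
$$
S_m(V)=\Big\{f\in H^0(V,mK_V)\ :\ \int_V|f|^{2/m}<\infty\Big\}.
$$
No metric is involved in this definition. The finite-dimensional space $S_m(U)$ is the space of cusp forms of weight $m$. For $m\geq 2$ there is the {\em Poincar\'e map}
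$$
\Theta:S_m(Y)\longrightarrow S_m(U),\qquad \Theta f=\sum_{\g\in\G}\g^*f,
$$
and the problem is to find its image and its kernel.

In higher dimension, surjectivity is classical for quotients of bounded homogeneous domains; see \cite{ea}. Koll\'ar takes up general coverings in \cite{ko}, Chapter 7, and obtains surjectivity under two hypotheses on the Bergman projection (\cite{ko}, 7.12). For a positive line bundle $L$ on a compact manifold, Lu and Zelditch \cite{lz} prove it for all sufficiently high powers of $L$, and leave open the problem of the least admissible power. For the asymptotic theory under assumptions of bounded geometry, see \cite{ilmm}. These works use $L^1$ sections for a Hermitian metric; when $U$ is compact, that space contains $S_m(Y)$. We know of no published result on the kernel for general coverings, nor of one on the image for open varieties with no assumption on the geometry at infinity.

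\medskip
This paper answers both questions for all $U$, $Y$ and $m\geq2$. By the Completeness Theorem \ref{main} and the Relations Theorem \ref{rel}, exactly one of the following occurs.

\smallskip
(A) $S_m(Y)=0$ for all $m\geq 2$.

(B) Some $S_m(Y)$ is nonzero and, for {\em every} $m\geq 2$, the map $\Theta$ is onto and its kernel is the closed linear span of the forms $\g^*f-f$.

\smallskip
\noindent
Case (B) holds if and only if $U$ has a nonzero cusp form and the general fiber of its logarithmic Iitaka fibration has finite monodromy in $\G$. In particular it holds for all coverings of a variety of log general type, whatever the monodromy at infinity.

Both theorems come from Proposition \ref{vol}, which provides a volume form on $Y$ with {\em finite mass}, positive curvature and controlled zeros. We construct it by an iteration. Each step solves $\db$-equations with the exponential weights used for off-diagonal Bergman kernel estimates (\cite{del}, \cite{lz}), and converts this vanishing into a Poincar\'e series by an equivariant form of Weil's double complex argument \cite{we}. The use of H\"older's inequality along the iteration is modeled on \cite{pa} and \cite{bp}. A step that spends an amount $t$ of curvature gains integrability of order $\sqrt t$, and this is what lets us reach the weight two. Infinite monodromy at the boundary, where $Y$ has no analytic compactification, is dealt with in Lemmas \ref{bdry} and \ref{unif}.

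As an application we show that, on quadratic differentials, $\Theta$ is a strict contraction exactly when $\G$ is not amenable. For curves this is McMullen's solution \cite{mc} of Kra's theta conjecture.

\medskip
\S2 fixes the geometric setting and contains two lemmas on $\db$. The image of $\Theta$ is found in \S3, the applications are in \S4, and the kernel is found in \S5.

\section{Notation and preliminaries}

Varieties are complex and irreducible, and $n=\dim U$. Coverings are connected, unramified and Galois. Objects on $U$ are pulled back to $Y$ without change of notation. We write $dd^c=i\partial\db$, and $C$ denotes a constant that may change from line to line.

A volume form $\Om$ is {\em psh} if the logarithm of its density in holomorphic coordinates is plurisubharmonic and not identically $-\infty$. Sums and weighted geometric means of psh volume forms are psh. A volume form on $Y$ is {\em moderate} if $\g^*\Om\leq C_\g\Om$ for every $\g\in\G$.

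For $m\geq 2$ the space $S_m(Y)$ is complete for the distance $\int|f-f'|^{2/m}$. The mean value inequality gives $\sum_\g\sup_K|\g^*f|^{2/m}<\infty$ for $f\in S_m(Y)$ and $K$ compact. As $2/m\leq 1$, the series $\Theta f$ converges locally uniformly and $\int_U|\Theta f|^{2/m}\leq\int_Y|f|^{2/m}$.

Write $U=X\setminus D$, with $X$ smooth and projective and $D$ a simple normal crossing divisor. Then $S_m(U)=H^0(X,mK_X+(m-1)D)$; see \cite{sa}. Let $\s_D\leq 1$ be the norm of the canonical section of ${\cal O}_X(D)$ for a smooth metric. A volume form $\Om$ on $Y$ is {\em strictly integrable} if $\int_Y\s_D^{-\e}\Om<\infty$ for some $\e>0$. A form $f\in S_m(Y)$ is strictly integrable if $|f|^{2/m}$ is. None of these notions changes if $X$ is replaced by a higher smooth model and $U$, $Y$ by their pull-backs, and we do so freely.

We quote two theorems. The second is used only in \S5.

\begin{tm}\label{dem}
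{\rm (Cf. \cite{de}, Th\'eor\`eme 5.1)}
Let $V$ be a complete K\"ahler manifold of dimension $n$. Let $L$ be a line bundle with a singular metric $e^{-\Phi}$ such that $dd^c\Phi\geq\theta$, where $\theta$ is smooth and semipositive. Let $v$ be a square integrable $\db$-closed $L$-valued $(n,q)$-form, $q\geq1$. Then $v=\db u$ with
$$
\int|u|^2e^{-\Phi}dV\leq\int\langle[\theta,\Lambda]^{-1}v,v\rangle e^{-\Phi}dV,
$$
provided that the right-hand side is finite.
\end{tm}

\begin{tm}\label{bchm}
{\rm (Cf. \cite{bchm}, 1.1.2)}
If $(X,\Delta)$ is a projective klt pair with rational boundary, then the ring $\bigoplus_jH^0(X,\lfloor j(K_X+\Delta)\rfloor)$ is finitely generated.
\end{tm}

\begin{fact}\label{pow}
The power sums $p_j=\sum_ia_i^j$, $j\geq1$, of an absolutely summable sequence determine the set of its nonzero terms, and $\sup|a_i|=\limsup|p_j|^{1/j}$.
{\rm Indeed, $\sum p_jz^j$ is the Taylor series of the meromorphic function $\sum_ia_iz/(1-a_iz)$, whose poles are the points $1/a_i$.}
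\end{fact}

\medskip\noindent
{\bf The Iitaka fibration.}
Assume that some $S_m(U)$ is nonzero. On a suitable model, the Iitaka fibration of $K_X+D$ is a morphism $g:X\to Z$ with connected fibers onto a smooth projective variety; see \cite{ii}. The ratio of two sections of $m(K_X+D)$ is a rational function on $Z$. For every line bundle $H$ on $Z$, some $m_0(K_X+D)-g^*H$ with $m_0>0$ is effective. We may assume that $U\to Z$ is a smooth fiber bundle over the complement of a simple normal crossing divisor $\Sigma$. The fundamental group of its fiber maps onto a normal subgroup
$$
\G_0\subset\G .
$$
If $U$ is of log general type, then $\G_0$ is trivial. The power sum argument in the next lemma is that of Gromov and Koll\'ar; cf. \cite{ko}, Chapter 13.

\begin{lm}\label{nec}
If $S_m(Y)\neq0$ for some $m\geq2$, then $U$ has a nonzero cusp form and $\G_0$ is finite.
\end{lm}

\noindent{\em Proof.}
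Let $0\neq f\in S_m(Y)$ and $p_j=\Theta(f^j)\in S_{jm}(U)$. By Fact \ref{pow} some $p_j$ is nonzero. Replacing $f$ by a power, we may assume that $p_1\neq0$. Choose $y\in Y$ over $Z\setminus\Sigma$ at which neither $f$ nor $p_1$ vanishes. Let $F$ be the fiber of $U\to Z$ through $\pi(y)$, with the zeros of $p_1$ removed. The functions $p_j/p_1^j$ are constant on $F$. By Fact \ref{pow}, $f/p_1$ takes countably many values on $\pi^{-1}(F)$, so it is a nonzero constant on the component through $y$. This component contains $\G_0y$, and $f/p_1$ is summable on $\G y$. Hence $\G_0$ is finite.
\fin

\medskip\noindent
{\bf Sectors and narrow sets.}
{\em In the rest of this section $\G_0$ is trivial and $\dim Z>0$.}
Then $\G$ is the group of a covering $W\to Z\setminus\Sigma$, and over $Z\setminus\Sigma$ the covering $Y$ is the pull-back of $W$.

Fix a very ample line bundle $H$ on $Z$. Multiply a smooth positively curved metric on $H$ by $\prod_j(-\log|\varsigma_j|^2)^{\e_0}$, where the $\varsigma_j$ define the components of $\Sigma$ and have small norm. For small $\e_0$ its curvature $\omega$ is a complete K\"ahler metric on $Z\setminus\Sigma$ with bounded Ricci curvature. Near $\Sigma$ it is comparable to a product of Poincar\'e metrics of discs and punctured discs; see \cite{mm}, 6.2.1. We also write $\omega$ for its pull-backs. Fix nonzero sections $\xi$ of $H$ and $e$ of some $m_0(K_X+D)$ with ${\rm div}(e)\geq g^*{\rm div}(\xi)$.

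Let $B\subset X$ be a simple normal crossing divisor containing $D$, $g^{-1}(\Sigma)$, the critical locus of $g$ and the zeros of $e$. We may enlarge $B$ at will by passing to a higher model. Let $\s\leq\s_D$ be the norm of its canonical section and put $Y^\circ=\pi^{-1}(X\setminus B)$. There is an equivariant submersion $Y^\circ\to W$.

Fix $o\in W$. Let $\rho$ be the distance from $o$, viewed also as a function on $Y^\circ$, and put $\ell(\g)=\rho(\g o)$. The function $\ell$ is symmetric and subadditive, and
\begin{equation}\label{tri}
|\rho(\g y)-\rho(y)|\leq\ell(\g)\leq\rho(\g y)+\rho(y).
\end{equation}
By Bishop's inequality the volume of balls in $W$ grows at most exponentially. We can therefore fix $h>0$ with $\sum_\g e^{-h\ell(\g)}<\infty$.

\begin{defi}
{\rm We write $A\preceq A'$ on a subset of $Y^\circ$ if for every $\e>0$ there is $C_\e$ such that $A\leq C_\e\s^{-\e}A'$ there. A subset is {\em narrow} if $e^\rho\preceq1$ on it.}
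\end{defi}

A {\em chart} at $x\in X$ is a small coordinate polydisc $V=\Delta^n$ centered at $x$, with coordinates extending past its closure, in which $B=\{z_1\cdots z_r=0\}$. Put $z_j=e^{2\pi i\tau_j}$ for $j\leq r$, with $\tau_j$ in the upper half plane ${\mathbb H}$, and $z'=(z_{r+1},\ldots,z_n)$. Choose a lift $\iota:{\mathbb H}^r\times\Delta^{n-r}\to Y^\circ$. There is a homomorphism $\mu:{\mathbb Z}^r\to\G$ with $\iota(\tau+\nu,z')=\mu(\nu)\iota(\tau,z')$. The {\em sector} of the chart is the image under $\iota$ of
$$
\{0\leq{\rm Re}\,\tau_j\leq1,\quad {\rm Im}\,\tau_j\geq1,\quad |z'|\leq1/2\}.
$$
By the Schwarz lemma, the map ${\mathbb H}^r\times\Delta^{n-r}\to W$ is Lipschitz for the product hyperbolic metric. Hence sectors are narrow, and
\begin{equation}\label{per}
\ell(\mu(\nu))\leq C\log(2+|\nu|).
\end{equation}

Finitely many sectors project onto $X\setminus B$. If $T$ is any narrow set projecting onto $X\setminus B$, then by (\ref{tri}) the points of any other narrow set can be written as
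\begin{equation}\label{move}
y=\g y',\qquad y'\in T,\qquad e^{\ell(\g)}\preceq1.
\end{equation}

The real oriented blow-up of $Z$ along $\Sigma$ is a compact manifold with corners, and $W$ extends to a covering of it. On this covering choose a smooth function $\chi$ with compact support such that the translates $\chi_\g=\chi\circ\g^{-1}$ add up to $1$. Pull it back to $Y^\circ$. Its support is narrow and meets only finitely many of its translates. Since $\chi$ is smooth in polar coordinates, $|\db\chi|_\omega\preceq1$. We shall use the Whitney forms
$$
w_{\g_0\ldots\g_q}=q!\sum_{j=0}^q(-1)^j\chi_{\g_j}\,\db\chi_{\g_0}\wedge\cdots\wedge\widehat{\db\chi_{\g_j}}\wedge\cdots\wedge\db\chi_{\g_q}.
$$
They satisfy $\sum_{\g_0}w_{\g_0\ldots\g_q}=\db w_{\g_1\ldots\g_q}$ for $q\geq1$.

\medskip\noindent
{\bf Two lemmas on $\db$.}
Let $m\geq2$, $\delta\geq0$, and let $\Om$ be a psh volume form on $Y$. Let $\HH^q=\HH^q(m,\Om,\delta)$ be the Hilbert space of measurable sections on $Y^\circ$ of $mK_Y$ tensored with the pull-back of $\Lambda^{0,q}T^*W$, with the norm
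$$
\|u\|^2=\int_{Y^\circ}|u|_\omega^2\,\Om^{1-m}e^{\delta\rho}.
$$
Put $\CC^q=\{u\in\HH^q:\db u\in\HH^{q+1}\}$. If $\Om$ is moderate, then $\G$ acts on this complex by bounded operators. A holomorphic element of $\HH^0$ is locally square integrable on $Y$, so it extends holomorphically to $Y$.

\begin{lm}\label{dbar}
Suppose that $(m-1)\,dd^c\log\Om\geq\kappa\omega$ on $Y^\circ$ and that $\delta<\sqrt\kappa$. Then, for $q\geq1$, there is a bounded linear operator sending each $\db$-closed $v\in\HH^q$ to a solution $u\in\HH^{q-1}$ of $\db u=v$.
\end{lm}

\noindent{\em Proof.}
First let $\delta=0$. Let $\omega'$ be the pull-back of a complete K\"ahler metric on $X\setminus B$. Apply Theorem \ref{dem} to $\omega_t=\omega+t\omega'$, $t>0$, with $L=(m-1)K_Y$ and $\theta=\kappa\omega$. At a point, diagonalize $\omega$ with respect to $\omega_t$, with eigenvalues $\lambda_j\in[0,1]$. The components $v_J$ of $v$ involve only indices with $\lambda_j>0$. The integrand in Theorem \ref{dem} is
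$$
\sum_J\frac{|v_J|^2}{\kappa\sum_{j\in J}\lambda_j}\ \leq\ \sum_J\frac{|v_J|^2}{\kappa\prod_{j\in J}\lambda_j}=\frac{|v|^2_\omega}{\kappa}.
$$
So we get solutions $u_t$ of $\omega_t$-norm at most $\kappa^{-1/2}\|v\|$. As $t$ decreases to $0$, the density $|u|^2_{\omega_t}dV_{\omega_t}$ of an $(n,q-1)$-form increases. Its limit is $|u|^2_\omega$ if the antiholomorphic part of $u$ comes from $W$, and $+\infty$ otherwise. A weak limit of the $u_t$ is therefore a solution in $\HH^{q-1}$ with the same bound.

For any $v\in\HH^q$, let $Gv$ be the minimal solution for the orthogonal projection of $v$ on the closed forms. Then $\|G\|\leq\kappa^{-1/2}$, and $\db G+G\db=1$ on $\CC^q$ for $q\geq1$.

For general $\delta$, multiplication by $e^{\delta\rho/2}$ identifies our spaces with those for $\delta=0$. It turns $\db$ into $\db+\alpha$, where $\alpha=-\frac\delta2\db\rho\wedge$ has norm at most $\delta/2$. If $(\db+\alpha)v=0$, then
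$$
(\db+\alpha)Gv=v+\alpha Gv+G\alpha v .
$$
Thus $(\db+\alpha)G$ maps the closed subspace $\ker(\db+\alpha)$ to itself, and there it differs from the identity by an operator of norm at most $\delta/\sqrt\kappa<1$. It is therefore invertible on this subspace.
\fin

\medskip
In the next lemma $I$ is a set with an action of $\G$. It is a point in \S3 and a copy of $\G$ in \S5.

\begin{lm}\label{zig}
Let ${\cal D}^\bullet$ be a $\G$-stable complex of $mK$-valued $(0,q)$-forms on $Y^\circ\times I$, with differential $\db$, exact in positive degrees. Let $s$ be a $\G$-invariant holomorphic section of $mK$ such that $s\,w_{\g_0\ldots\g_q}\in{\cal D}^q$ for all $\g_0,\ldots,\g_q$. Then there is a holomorphic $f\in{\cal D}^0$ such that $f-\chi s$ is a finite sum of terms $\g^*u-u$ with $u\in{\cal D}^0$.
\end{lm}

\noindent{\em Proof.}
Call {\em $q$-chain} an alternating family $(u_{\g_0\ldots\g_q})$ of elements of ${\cal D}^\bullet$ which satisfies $\g^*u_{\g\g_0\ldots\g\g_q}=u_{\g_0\ldots\g_q}$ and vanishes outside finitely many $\G$-orbits of indices. For $q\geq1$ put $({\sf b}u)_{\g_1\ldots\g_q}=\sum_{\g_0}u_{\g_0\ldots\g_q}$. This sum is finite, ${\sf b}$ commutes with $\db$, and ${\sf b}^2=0$. A chain of $\db$-closed forms of positive degree is $\db$ of a chain: since $\G$ acts freely on the indices, we can solve on one representative of each orbit, translate, and antisymmetrize.

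The chains $c^q=(s\,w_{\g_0\ldots\g_q})$ satisfy ${\sf b}c^{q+1}=\db c^q$. Put $u^q=0$ for $q>n$. By descending induction on $q\geq1$, choose $q$-chains $u^q$ with values in ${\cal D}^{q-1}$ such that $\db u^q=c^q-{\sf b}u^{q+1}$. This is possible because
$$
\db(c^q-{\sf b}u^{q+1})={\sf b}c^{q+1}-{\sf b}(c^{q+1}-{\sf b}u^{q+2})=0 .
$$
The same computation for $q=0$ shows that $f=\chi s-\sum_\g u^1_{\g,1}$ is holomorphic. Finally $\g^*u^1_{\g,1}=-u^1_{\g^{-1},1}$, whence
$f-\chi s=\frac12\sum_\g(\g^*u^1_{\g,1}-u^1_{\g,1})$.
\fin

\section{A completeness theorem}

We now determine the image of $\Theta$. The statement should be compared with \cite{ko}, 7.12 and with \cite{lz}. It requires no estimate of a Bergman kernel, the canonical bundle need not be ample or even big, and the weight is independent of the variety.

\begin{tm}\label{main}
{\rm ({\bf Completeness})}
Let $\pi:Y\to U$ be a covering of a smooth quasi-projective variety. The following conditions are equivalent.

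\noindent
{\rm (\ref{main}.1)} $S_m(Y)\neq0$ for some $m\geq2$.

\noindent
{\rm (\ref{main}.2)} $S_m(U)\neq0$ for some $m\geq2$, and $\G_0$ is finite.

\smallskip\noindent
If they hold, then for every $m\geq2$ and every $s\in S_m(U)$ there is a strictly integrable $f\in S_m(Y)$ with $\Theta f=s$.
\end{tm}

\begin{rmk}\label{red}
{\rm By Lemma \ref{nec}, it is enough to deduce the last assertion from (\ref{main}.2). Since $\G_0$ is then finite, we may replace $Y$ by $Y/\G_0$. If $Z$ is a point, the covering becomes trivial. We may therefore work in the setting of \S2, with $\G_0$ trivial and $\dim Z>0$.}
\end{rmk}

The first step is to bound a Poincar\'e series by a rapidly damped supremum of its terms. Away from $B$ this follows from the closedness of ideals of holomorphic functions. Along $B$ the terms are multivalued, and we first replace them by single-valued functions. Norms of pluricanonical forms are taken in a smooth metric on $X$.

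\begin{lm}\label{bdry}
Let $f\in H^0(Y,kK_Y)$. Assume that $\sum_\g|\g^*f|$ converges locally uniformly on $Y^\circ$ and is $O(\s^{-A})$ for some integer $A$. Put $\vartheta=\sum_\g\g^*f$. Then, for every $\lambda>0$,
$$
|\vartheta|\ \preceq\ E:=\sup_\g e^{-\lambda\ell(\g)}|\g^*f|\qquad\mbox{on every narrow set.}
$$
\end{lm}

\noindent{\em Proof.}
We have $E(\g y)\geq e^{-\lambda\ell(\g)}E(y)$. By (\ref{move}) and the compactness of $X$, it is enough to fix $\e\in(0,1)$ and a chart $V$ at a point $x$, and to prove that $|\vartheta|\leq C\s^{-\e}E$ on the part of the sector lying over some neighborhood of $x$.

Let $f_\g(\tau,z')$ be the coefficient of $(z_1\cdots z_r)^A\iota^*\g^*f$ in the frame $(dz_1\wedge\cdots\wedge dz_n)^k$, and put $E'=|z_1\cdots z_r|^AE$. Then
$$
\sum_\g|f_\g|\leq C,\qquad f_\g(\tau+\nu,z')=f_{\g\mu(\nu)}(\tau,z').
$$
For a large integer $L$ let $\beta(\tau)=\prod_{j\leq r}(\sin\tau_j/\tau_j)^{2L}$. This entire function is nonnegative on ${\mathbb R}^r$, and
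$$
|\beta(\tau)|\leq C\prod_je^{2L|{\rm Im}\,\tau_j|}(1+|{\rm Re}\,\tau_j|)^{-2L}.
$$
Let $r_0$ be the rank of $\ker\mu$. For $R\geq R_0:=L/\e$ define
$$
u_{R,\g}=R^{-r_0}\sum_{\nu\in{\mathbb Z}^r}\beta\Big(\frac{\tau+\nu}R\Big)f_\g(\tau+\nu,z').
$$
This function is periodic in $\tau$, so it is holomorphic on $V\setminus B$. It is $O(|z_1\cdots z_r|^{-\e})$, so it extends holomorphically to $V$. By (\ref{per}) we have $|f_{\g\mu(\nu)}|\leq C_\g(2+|\nu|)^{C\lambda}E'$. If $L$ is large in terms of $\lambda$ and the chart, it follows that
\begin{equation}\label{gen}
|u_{R,\g}|\leq C_{R,\g}\,\s^{-\e}E'\qquad\mbox{on the sector.}
\end{equation}

Now group the terms of $u_{R,\g}$ by cosets $\nu_0+\ker\mu$. The coefficient of $f_{\g\mu(\nu_0)}(\tau,z')$ is the Riemann sum
$$
R^{-r_0}\sum_{\nu\in\ker\mu}\beta\Big(\frac{\tau+\nu_0+\nu}R\Big).
$$
For $2L>r$ and $\tau$ in a compact set, it is bounded uniformly in $R$ and $\nu_0$. As $R\to\infty$ it tends to a constant $c_0>0$, namely the suitably normalized integral of $\beta$ over the real span of $\ker\mu$. By dominated convergence,
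$$
u_{R,\g}\longrightarrow c_0\sum_{\g'\in\g\,{\rm im}\,\mu}f_{\g'}.
$$
The convergence is locally uniform on $V\setminus B$, hence on $V$ by the maximum principle.

Let $J\subset{\cal O}_{X,x}$ be the ideal generated by all the $u_{R,\g}$ with $R\geq R_0$. By Krull's intersection theorem, $J$ is closed under locally uniform limits of holomorphic functions on $V$. Hence it contains each of the above coset sums, and then also their sum $\sum_\g f_\g$. Near $x$ this last function is thus a finite combination of the $u_{R,\g}$ with holomorphic coefficients. Now (\ref{gen}) gives the required bound.
\fin

\begin{pr}\label{vol}
Let $0\neq s\in S_m(U)$, assume that $B$ contains the zeros of $s$, and let $\eta>0$. There is a psh volume form $\Om$ on $Y$ such that

\noindent
{\rm (\ref{vol}.1)} $\Om$ is moderate and strictly integrable;

\noindent
{\rm (\ref{vol}.2)} $dd^c\log\Om\geq\kappa\omega$ on $Y^\circ$, for some $\kappa>0$;

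\noindent
{\rm (\ref{vol}.3)} $\s^\eta|s|^{2/m}\preceq\Om$ on every narrow set.
\end{pr}

\noindent{\em Proof.}
We start from an invariant volume form and improve its decay in finitely many steps.

\smallskip\noindent
STEP I: {\em the invariant volume form.}

\noindent
For a positive integer $l$ put $M=lm+m_0$ and
$$
\Psi=\big(|s^le|^2/|\xi|^2\big)^{1/M},
$$
where $|\xi|$ is taken in the metric on $H$ with curvature $\omega$. Since ${\rm div}(e)\geq g^*{\rm div}(\xi)$, this is a psh volume form on $U$, and $dd^c\log\Psi\geq\omega/M$ outside $B$. Its density on $X$ lies between two powers of $\s$, up to constants. It is $O(\s_D^{2/M-2})$, because $s$ vanishes on $D$ as a section of $m(K_X+D)$. So $\s^{-\e}\Psi$ is integrable on $U$ for small $\e$. Cover $Y^\circ$ by the translates of a finite union $T$ of sectors. By (\ref{tri}), for small $\e>0$,
\begin{equation}\label{ent}
\int_Y\s^{-\e}e^{-h\rho}\Psi\leq\sum_\g e^{-h\ell(\g)}\int_T\s^{-\e}e^{h\rho}\Psi<\infty .
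\end{equation}

Put $c=1/(2h\sqrt M)$. Choose a multiple $k\geq4$ of $M$ with $c\sqrt{k-1}\geq1$, and let $\vartheta=(s^le)^{k/M}\in S_k(U)$. Then $|\vartheta|^{2/k}\preceq\Psi$. Moreover,
$$
|\vartheta|^{2/k}\big/|s|^{2/m}=\big(|e|^{2/m_0}\big/|s|^{2/m}\big)^{m_0/M}.
$$
We fix $l$ so large that $\s^\eta|s|^{2/m}\leq C|\vartheta|^{2/k}$.

Say that a moderate psh volume form $\Om$ on $Y$ {\em has exponent} $a>0$ if $|\vartheta|^{2/k}\preceq\Om$ on narrow sets and $(\Om/\Psi)^{1/a}\Psi$ is strictly integrable. By convention, $\Psi$ has exponent $0$.

\smallskip\noindent
STEP II: {\em let $\Om$ have exponent $a$, let $0<t\leq k-1$, and assume that
$$
b:=1+(k-1-t)\,a+c\sqrt t\ \geq\ 2 .
$$
Then there is a volume form of exponent $b/k$.}

\noindent
Define $\Om_t$ by $\Om_t^{k-1}=\Om^{k-1-t}\Psi^t$, and put $\delta=hc\sqrt t=\frac12\sqrt{t/M}$. Lemma \ref{dbar} applies to $\HH^\bullet(k,\Om_t,\delta)$ with $\kappa=t/M$. On the support of a Whitney form $w$, the integrands defining $\|\vartheta w\|$ and $\|\vartheta\,\db w\|$ are $\preceq|\vartheta|^{2/k}$. They are therefore integrable. Lemma \ref{zig} gives a holomorphic $f\in\HH^0$ such that $f-\chi\vartheta$ is a finite sum of terms $\g^*u-u$ with $u\in\HH^0$.

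For any $u\in\HH^0$ write
$$
\s^{-\e}\frac{|u|^2}{\Psi^k}=\frac{|u|^2\Om_t^{1-k}e^{\delta\rho}}{\Psi}\cdot\Big(\frac\Om\Psi\Big)^{k-1-t}\cdot\s^{-\e}e^{-\delta\rho}.
$$
With respect to the measure $\Psi$, the three factors are in $L^p$ with $1/p$ equal to $1$, $(k-1-t)a$ and $\delta/h$ respectively. For the third factor this holds for small $\e$, by (\ref{ent}). H\"older's inequality shows that
\begin{equation}\label{hol}
\big(|u|^2/\Psi^k\big)^{1/b}\,\Psi\quad\mbox{is strictly integrable.}
\end{equation}
Since $2/b\leq1$, the translates of $u$ are absolutely summable almost everywhere. Consequently $\sum_\g\g^*f=\vartheta$.

Apply (\ref{hol}) to $f$ and use the mean value inequality on polydiscs of radius a small multiple of $\s$. We find that $\sum_\g|\g^*f|^{2/b}$, and hence $\sum_\g|\g^*f|$, converges locally uniformly on $Y^\circ$ and grows at most like a power of $1/\s$. By the maximum principle the convergence is locally uniform on $Y$. Put
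$$
\Om'=\Big(\sum_\g e^{-bh\ell(\g)}|\g^*f|^2\Big)^{1/k}.
$$
This is a psh volume form on $Y$. It is moderate, since $\ell$ is subadditive. By Lemma \ref{bdry}, $|\vartheta|^{2/k}\preceq\Om'$ on narrow sets. Finally,
$$
(\Om'/\Psi)^{k/b}\leq\sum_\g e^{-h\ell(\g)}\,\g^*\big(|f|^2/\Psi^k\big)^{1/b},
$$
so that $\Om'$ has exponent $b/k$ by (\ref{hol}).

\smallskip\noindent
STEP III: {\em iteration.}

\noindent
Step II with $\Om=\Psi$ and $t=k-1$ gives an exponent $a_1\geq2/k$. From then on take $t=\min(1,c^2/4)$, so that $c\sqrt t\geq2t$. If $a\geq2/k$, then $b\geq1+2(k-2)/k\geq2$, and so $b/k\geq 2/k$. Hence Step II can be repeated indefinitely. It yields exponents with
$$
k\,a_{j+1}=1+(k-1-t)\,a_j+c\sqrt t,\qquad\lim_ja_j=\frac{1+c\sqrt t}{1+t}>1 .
$$
Thus some volume form $\Om'$ has exponent $a>1$. Then $\Om=\Om'^{\,1/a}\Psi^{1-1/a}$ has the three required properties, with $\kappa=(1-1/a)/M$.
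\fin

\medskip\noindent
{\em Proof of Theorem \ref{main}.}
We use the reductions of Remark \ref{red}. Let $0\neq s\in S_m(U)$, and enlarge $B$ so that it contains the zeros of $s$. Choose $\eta>0$ with $\int_U\s^{-m\eta}|s|^{2/m}<\infty$, and let $\Om$ be given by Proposition \ref{vol}. Lemma \ref{dbar} applies to $\HH^\bullet(m,\Om,0)$. On narrow sets
$$
|s|^2\Om^{1-m}\preceq\s^{-(m-1)\eta}|s|^{2/m},
$$
so the products of $s$ with the Whitney forms belong to $\CC^\bullet$. Let $f$ be given by Lemma \ref{zig}. For $u\in\HH^0$ and $\e\geq0$, H\"older's inequality gives
\begin{equation}\label{emb}
\int_Y\s_D^{-\e(m-1)/m}|u|^{2/m}\leq\|u\|^{2/m}\Big(\int_Y\s_D^{-\e}\Om\Big)^{1-1/m}.
\end{equation}
Thus $f$ is strictly integrable. Moreover, the translates of each term $\g^*u-u$ are absolutely summable almost everywhere, with sum zero. Therefore $\Theta f=\sum_\g\g^*(\chi s)=s$.
\fin

\section{Applications}

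The conditions of Theorem \ref{main} are automatic when $K_X+D$ is big.

\begin{cor}\label{lgt}
{\rm (Cf. \cite{ah}, \cite{be} for $n=1$)}
Let $U$ be of log general type. For every covering of $U$ and every $m\geq2$, each element of $H^0(X,mK_X+(m-1)D)$ is the Poincar\'e series of a holomorphic form $f$ with $\int_Y|f|^{2/m}<\infty$.
\end{cor}

For instance, if $D\subset{\mathbb P}^n$ is a simple normal crossing divisor of degree $d\geq n+2$, this applies to the forms given by all homogeneous polynomials of degree $(m-1)d-m(n+1)$.

\medskip\noindent
{\bf The norm of the Poincar\'e map.}
For $m=2$ our spaces are Banach spaces with norm $\int|f|$, and $\|\Theta\|\leq1$. Kra's theta conjecture asserted that the inequality is strict for the universal covering of a hyperbolic Riemann surface of finite type. The second half of the proof below follows the circle of ideas of \cite{mc2} and \cite{bd}.

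\begin{pr}\label{kra}
{\rm (Cf. \cite{mc} for $n=1$)}
Assume that $S_2(U)\neq0$. Then $\Theta:S_2(Y)\to S_2(U)$ has norm one if and only if $\G$ is amenable and $\G_0$ is finite.
\end{pr}

\noindent{\em Proof.}
Let $\G$ be amenable and $\G_0$ be finite. By Theorem \ref{main} there is $f$ with $\Theta f=s\neq0$. Let $A_j$ be a left F\o lner sequence and $f_j=|A_j|^{-1}\sum_{\g\in A_j}\g^*f$. Then $\Theta f_j=s$. By the F\o lner condition, $\sum_\g|\g^*f_j|$ tends pointwise to $|s|$. It is dominated by $\sum_\g|\g^*f|$, so that $\|f_j\|\to\|s\|$.

Conversely, let $\|\Theta\|=1$. Then $\G_0$ is finite by Lemma \ref{nec}. As $S_2(U)$ is finite-dimensional, there are $f_j$ of norm one with $\Theta f_j\to s$ and $\|s\|=1$. The functions $\varphi_j=f_j/s$ are holomorphic on the connected manifold $Y'=\{s\neq0\}\subset Y$. They satisfy $\int|\varphi_j||s|=1$ and $\int\varphi_j|s|\to1$. By the Cauchy--Schwarz inequality, $\int|{\rm Im}\,\varphi_j||s|\to0$. Interior estimates for harmonic functions give $\sum_\g\sup_K|d(\varphi_j\circ\g)|\to0$ for every compact $K\subset Y'$. Fix $y\in Y'$ and $\g'\in\G$, and let $K$ be a path from $y$ to $\g'y$. We get
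$$
\sum_\g|\varphi_j(\g\g'y)-\varphi_j(\g y)|\to0,\qquad\mbox{while}\qquad\sum_\g\varphi_j(\g y)\to1 .
$$
So $\ell^1(\G)$ has almost invariant vectors, and $\G$ is amenable.
\fin

\section{The relations among Poincar\'e series}

We turn to Poincar\'e's second question. The method of \S3 is applied to all the translates of a form at once, and for this we need estimates that are summable over the group.

\begin{tm}\label{rel}
{\rm ({\bf Relations})}
Let $\pi:Y\to U$ be a covering of a smooth quasi-projective variety, and let $m\geq2$. The kernel of $\Theta:S_m(Y)\to S_m(U)$ is the closed linear span of the forms $\g^*f-f$, with $\g\in\G$ and $f\in S_m(Y)$.
\end{tm}

We may assume that $S_m(Y)\neq0$, so that Theorem \ref{main} applies. A form differs from its average over the finite group $\G_0$ by an element of the span in question. As in Remark \ref{red}, we may therefore assume that $\G_0$ is trivial and $\dim Z>0$.

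\begin{lm}\label{dense}
The strictly integrable forms in $\ker\Theta$ are dense in $\ker\Theta$.
\end{lm}

\noindent{\em Proof.}
By Theorem \ref{main}, $\Theta$ has a linear right inverse with strictly integrable values. It is continuous, since $S_m(U)$ is finite-dimensional. So it is enough to approximate an arbitrary nonzero $f\in S_m(Y)$ by strictly integrable forms.

Theorem \ref{main} also gives a strictly integrable $f_0\neq0$ of some weight $m'$. Put $\Om_0=|f_0|^{2/m'}$ and $\varphi=\log(|f|^{2/m}/\Om_0)$. For $0<t<1/2$ let
$$
\Om_t=|f|^{2/m}\,(e^{-t\varphi}+e^{-2t\varphi}).
$$
This is a sum of two weighted geometric means of $|f|^{2/m}$ and $\Om_0$. It is therefore psh and strictly integrable, and its mass is bounded independently of $t$.

Remove the zeros of $ff_0$ from the inverse image of an affine open subset of $U$. On the resulting Stein manifold $\varphi$ is pluriharmonic, and
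$$
dd^c\log\Om_t=\frac{t^2e^{t\varphi}}{(1+e^{t\varphi})^2}\ i\partial\varphi\wedge\db\varphi .
$$
Let $\zeta:{\mathbb R}\to[0,1]$ be smooth, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Where $1\leq t\varphi\leq2$, the volume forms $\Om_t$ and $|f|^{2/m}$ are uniformly comparable. Theorem \ref{dem} gives $u_t$ with $\db u_t=\db(\zeta(t\varphi)f)$ and
$$
\int|u_t|^2\Om_t^{1-m}\leq C\int_{\{t\varphi\geq1\}}|f|^{2/m}\longrightarrow0\qquad(t\to0).
$$
The form $f_t=\zeta(t\varphi)f-u_t$ is locally square integrable on $Y$, so it extends holomorphically. By (\ref{emb}) with $\Om_t$ in place of $\Om$, the volume form $|u_t|^{2/m}$ is strictly integrable and its mass tends to zero. Also $|\zeta(t\varphi)f|^{2/m}\leq e^{2/t}\Om_0$. Hence $f_t$ is strictly integrable and $f_t\to f$.
\fin

\begin{lm}\label{unif}
Let $0\neq f\in S_m(Y)$ be strictly integrable. There are $k\geq2$ and nonzero forms $s_1,\ldots,s_N\in S_k(U)$ with the following property. Put $\Om_1=(\sum|s_i|^2)^{1/k}$. On a suitable model, with $B$ containing the zeros of the $s_i$, there are numbers $a_\g$ such that $\sum_\g a_\g^{2/m}<\infty$ and
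$$
|\g^*f|^{2/m}\preceq a_\g^{2/m}\,\Om_1
$$
on every narrow set, with constants independent of $\g$.
\end{lm}

\noindent{\em Proof.}
The volume form $\Om_f=\sum_\g|\g^*f|^{2/m}$ on $U$ satisfies $\int\s_D^{-2\e}\Om_f<\infty$ for some rational $\e\in(0,1)$. The forms $p_j=\Theta(f^j)$ are not all zero, and $|p_j|^{2/jm}\leq\Om_f$. They therefore lie in the log canonical ring of the klt pair $(X,(1-\e)D)$. By Theorem \ref{bchm}, for some $k\geq2$ the $k$-th Veronese subring is generated by elements $s_1,\ldots,s_N$ of degree $k$. These are cusp forms. Since $p_j^k$ is a homogeneous polynomial in the $s_i$, each function $|p_j|^{2/jm}/\Om_1$ is bounded.

Pass to a model on which the moving part of the linear system spanned by the $s_i$ is free, and let $B$ contain their zeros. In a chart, the density of $\Om_1$ is then comparable to $\prod_{i\leq r}|z_i|^{2\alpha_i}$, for some real $\alpha_i>-1$. The density of $|p_j|^{2/jm}$ divided by this product is plurisubharmonic and bounded outside $B$. It is thus at most its maximum on the distinguished boundary of the polydisc. That boundary avoids $B$, so the inequality $|p_j|^{2/jm}\leq\Om_f$ bounds the maximum independently of $j$. By Fact \ref{pow},
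$$
|f|^{2/m}\leq C\,\Om_1\qquad\mbox{on }Y^\circ .
$$

Fix finitely many charts whose sectors project onto $X\setminus B$. Let $K\subset Y^\circ$ be the compact set of the points of these sectors at which all ${\rm Im}\,\tau_j=1$. Put $\lambda=hm/2$ and
$$
a_\g=\sup_{\g'}\ e^{-\lambda\ell(\g')}\sup_K|(\g\g')^*f| .
$$
Then $\sum a_\g^{2/m}<\infty$ and $a_{\g\g'}\leq e^{\lambda\ell(\g')}a_\g$.

In one of these charts, let $F_\g(\tau,z')$ be the coefficient of $\iota^*\g^*f$ divided by $\prod_je^{2\pi im\alpha_j\tau_j}$. We have just shown that this holomorphic function is bounded. It satisfies $|F_\g(\tau+\nu,z')|=|F_{\g\mu(\nu)}(\tau,z')|$. By (\ref{per}) there are $C$ and $L$, independent of $\g$, such that
$$
|F_\g(\tau,z')|\leq C\,a_\g\prod_j|\tau_j|^L
$$
whenever $|z'|\leq1/2$ and all ${\rm Im}\,\tau_j=1$. Apply the Phragm\'en--Lindel\"of principle to $F_\g\prod\tau_j^{-L}$, one variable at a time. The same inequality follows whenever all ${\rm Im}\,\tau_j\geq1$. On the sector $\prod|\tau_j|^L\preceq1$, so the lemma holds there. It extends to all narrow sets by (\ref{move}) and the inequality $a_{\g\g'}\leq e^{\lambda\ell(\g')}a_\g$.
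\fin

\medskip\noindent
{\em Proof of Theorem \ref{rel}.}
The kernel is closed and contains the forms $\g^*f-f$. For the converse, by Lemma \ref{dense} it is enough to treat a strictly integrable $f\neq0$ with $\Theta f=0$. Take $s_i$, $\Om_1$ and $a_\g$ as in Lemma \ref{unif}, and $\eta>0$ with $\int_U\s^{-m\eta}\Om_1<\infty$. Let $\Om$ be the sum of the volume forms that Proposition \ref{vol} attaches to the $s_i$ and $\eta$. It satisfies (\ref{vol}.1) and (\ref{vol}.2), and $\s^\eta\Om_1\preceq\Om$ on narrow sets. In $\HH^\bullet(m,\Om,0)$ we therefore have, for each Whitney form $w$,
\begin{equation}\label{sum}
\|w\,\g^*f\|+\|\db w\,\g^*f\|\leq C_w\,a_\g .
\end{equation}

Let $\G$ act on $Y^\circ\times\G$ by $\g'(y,\g)=(\g'y,\g\g'^{-1})$. A form on this manifold is a family ${\bf u}=(u_\g)$ of forms on $Y^\circ$. Let ${\cal D}^q$ consist of the families with
$$
u_\g\in\CC^q,\qquad\sum_\g\big(\|u_\g\|+\|\db u_\g\|\big)^{2/m}<\infty,\qquad\sum_\g u_\g=0 .
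$$
This complex is $\G$-stable. It is exact in positive degrees, as one sees by applying the bounded linear operator of Lemma \ref{dbar} to each component. The family ${\bf s}=(\g^*f)$ is invariant and holomorphic. Its products with the Whitney forms lie in ${\cal D}^\bullet$, by (\ref{sum}) and because $\Theta f=0$. Lemma \ref{zig} gives a holomorphic family ${\bf k}=(k_\g)\in{\cal D}^0$ such that ${\bf k}-\chi{\bf s}$ is a finite sum of terms $\g'^*{\bf u}-{\bf u}$.

For ${\bf u}\in{\cal D}^0$, inequality (\ref{emb}) gives $\sum_\g\int|u_\g|^{2/m}<\infty$. So the series
$$
P({\bf u})=\sum_\g(\g^{-1})^*u_\g
$$
converges in $L^{2/m}$. We have $P(\g'^*{\bf u})=P({\bf u})$ and $P(\chi{\bf s})=\sum_\g\chi_\g f=f$. Hence $P({\bf k})=f$. Since $\sum_\g k_\g=0$, we obtain
$$
f=\sum_\g\big((\g^{-1})^*k_\g-k_\g\big),\qquad k_\g\in S_m(Y),\qquad\sum_\g\int_Y|k_\g|^{2/m}<\infty .
$$
This series converges in $S_m(Y)$, and the theorem follows.
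\fin

\begin{cor}
Assume that the conditions of Theorem \ref{main} hold, for example that $U$ is of log general type. For every $m\geq2$, composition with $\Theta$ identifies the dual of $S_m(U)$ with the space of $\G$-invariant continuous linear functionals on $S_m(Y)$.
\end{cor}

\noindent{\em Proof.}
Such a functional vanishes on $\ker\Theta$ by Theorem \ref{rel}, and $\Theta$ is onto by Theorem \ref{main}.
\fin

\begin{rmk}
{\rm The weight cannot be lowered to one. The threefold of general type of Ein and Lazarsfeld \cite{el} has $p_g>0$, whereas $H^0(K_X\otimes P)=0$ for general $P\in{\rm Pic}^0(X)$. By Fourier transform, its maximal free abelian covering has $S_1(Y)=0$.}
\end{rmk}

\begin{rmk}
{\rm When $U$ is projective, every form in $S_m(Y)$ is strictly integrable. The proof then writes each element of $\ker\Theta$ as a convergent series with one term for each element of $\G$. For open $U$ we have obtained such a series only for the strictly integrable elements.}
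\end{rmk}

\begin{thebibliography}{99}

\bibitem{ah} L.V. Ahlfors, Eine Bemerkung \"uber Fuchssche Gruppen, Math. Z. 84 (1964).

\bibitem{bd} D.E. Barrett, J. Diller, Contraction properties of the Poincar\'e series operator, Michigan Math. J. 43 (1996).

\bibitem{bp} B. Berndtsson, M. P\u aun, Bergman kernels and subadjunction, arXiv:1002.4145.

\bibitem{be} L. Bers, Automorphic forms and Poincar\'e series for infinitely generated Fuchsian groups, Amer. J. Math. 87 (1965).

\bibitem{bchm} C. Birkar, P. Cascini, C.D. Hacon, J. McKernan, Existence of minimal models for varieties of log general type, J. Amer. Math. Soc. 23 (2010).

\bibitem{del} H. Delin, Pointwise estimates for the weighted Bergman projection kernel in ${\mathbb C}^n$, using a weighted $L^2$ estimate for the $\db$ equation, Ann. Inst. Fourier 48 (1998).

\bibitem{de} J.-P. Demailly, Estimations $L^2$ pour l'op\'erateur $\db$ d'un fibr\'e vectoriel holomorphe semi-positif au-dessus d'une vari\'et\'e k\"ahl\'erienne compl\`ete, Ann. Sci. \'Ecole Norm. Sup. 15 (1982).

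\bibitem{ea} C.J. Earle, Some remarks on Poincar\'e series, Compositio Math. 21 (1969).

\bibitem{el} L. Ein, R. Lazarsfeld, Singularities of theta divisors and the birational geometry of irregular varieties, J. Amer. Math. Soc. 10 (1997).

\bibitem{he} D.A. Hejhal, Monodromy groups and Poincar\'e series, Bull. Amer. Math. Soc. 84 (1978).

\bibitem{ii} S. Iitaka, {\em Algebraic Geometry}, Graduate Texts in Mathematics 76, Springer, 1982.

\bibitem{ilmm} L. Ioos, W. Lu, X. Ma, G. Marinescu, Bergman kernels and Poincar\'e series, arXiv:2603.04842.

\bibitem{ko} J. Koll\'ar, {\em Shafarevich Maps and Automorphic Forms}, Princeton University Press, 1995.

\bibitem{kr} I. Kra, On the vanishing of and spanning sets for Poincar\'e series for cusp forms, Acta Math. 153 (1984).

\bibitem{lj} G.M. Ljan, On the kernel of the Poincar\'e $\theta$-operator, Soviet Math. Dokl. 17 (1976).

\bibitem{lz} Z. Lu, S. Zelditch, Szeg\H o kernels and Poincar\'e series, J. Anal. Math. 130 (2016); arXiv:1309.7088.

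\bibitem{mm} X. Ma, G. Marinescu, {\em Holomorphic Morse Inequalities and Bergman Kernels}, Progress in Mathematics 254, Birkh\"auser, 2007.

\bibitem{mc} C. McMullen, Amenability, Poincar\'e series and quasiconformal maps, Invent. Math. 97 (1989).

\bibitem{mc2} C. McMullen, Amenable coverings of complex manifolds and holomorphic probability measures, Invent. Math. 110 (1992).

\bibitem{pa} M. P\u aun, Siu's invariance of plurigenera: a one-tower proof, J. Differential Geom. 76 (2007).

\bibitem{sa} F. Sakai, Kodaira dimensions of complements of divisors, in {\em Complex Analysis and Algebraic Geometry}, Iwanami Shoten, 1977.

\bibitem{we} A. Weil, Sur les th\'eor\`emes de de Rham, Comment. Math. Helv. 26 (1952).

\end{thebibliography}

\bigskip\noindent
2020 {\em Mathematics Subject Classification}: 32N10, 32Q30, 32J25, 14E20.

\smallskip\noindent
{\em Keywords and phrases}: Poincar\'e series, cusp forms, infinite coverings, logarithmic Iitaka fibration, $L^2$ estimates, amenability.

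\end{document}
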